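# Quantum mirrors of del Pezzo surfaces are spherical generalized double affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bousseau quantized the Gross–Hacking–Keel mirror of a Looijenga pair using higher genus curve counts. He asked how the result compares, for a del Pezzo surface of degree 3, 2 or 1 with a nodal anticanonical curve, with the quantization of Etingof, Oblomkov and Rains. We prove that the two are isomorphic, with an exact matching of parameters, wherever the spherical algebra is defined. For every positive pair we also determine the centre of the quantum mirror at roots of unity of odd order. For every pair we show that the quantization exists over the whole Gross–Hacking–Keel base.

## 1. Introduction

### 1.1. Known results

We work over $\mathbb C$. Let $(Y,D)$ be a Looijenga pair with tropicalization $B$. Let $P\supset NE(Y)$ be the monoid of lattice points of a strictly convex rational polyhedral cone, and put $R=\mathbb C[P]$. The mirror family of [GHK1] is defined over the completion of $R$ along a radical monomial ideal $J_{\min}$.

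Bousseau's main theorem [B1, Theorems 1.1 and 2.7–2.9] quantizes this family along a possibly larger ideal $J_{\min}^\hbar$. The structure constants are Laurent polynomials in $v=q^{1/2}$. If $(Y,D)$ is *positive*, meaning that $(D_i\cdot D_j)$ is not negative semidefinite, both ideals vanish. One then has an algebra
$$A=\bigoplus_{p\in B(\mathbb Z)}R[v^{\pm1}]\,\vartheta_p .$$
Write $A_{v,t}$ for its fibre at $v\in\mathbb C^*$ and $t\in T_Y=\operatorname{Hom}(\operatorname{Pic}Y,\mathbb C^*)$, and put $X_t=\operatorname{Spec}A_{1,t}$.

The following is known about these algebras.

* They have been identified in cases where the scattering diagram can be computed: the quintic del Pezzo surface with a pentagon [B1, §6], the cubic surface with a triangle of lines [B3], and a three-nodal orbifold cubic [BC].
* Lai and Zhou identified the commutative fibres $X_t$ for all positive pairs [LZ].
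* In the cluster setting, Mandel proved a quantum Frobenius identity for theta functions [M], and Davison and Mandel proved positivity [DM].
* Structure constants are related to descendant invariants in [KSU].

After stating his main theorem, Bousseau poses the problem of comparing it with [EOR] for del Pezzo surfaces of degree at most 3 with nodal boundary. He notes that the scattering diagrams are then "extremely complicated and new ideas are probably required" [B1, §1.2]. Related quantum del Pezzo surfaces are studied by generators and relations in [EG, CMR]. To my knowledge the comparison has remained open in all three degrees.

### 1.2. New results

For $d=3,2,1$ put, respectively,
$$(d_1,d_2,d_3)=(3,3,3),\ (2,4,4),\ (2,3,6),\qquad \ell=d_3,\qquad n=9-d .$$
For $u=(u_{kj})$ with $u_{kj}\in\mathbb C^*$, the generalized double affine Hecke algebra $H(u)$ of type $E_n$ has generators $T_1,T_2,T_3$ and relations
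$$\prod_{j=1}^{d_k}(T_k-u_{kj})=0\quad(k=1,2,3),\qquad T_1T_2T_3=1 .$$
If $u_{3\ell}\ne u_{3j}$ for all $j<\ell$, it contains the idempotent
$$e=\prod_{j<\ell}\frac{T_3-u_{3j}}{u_{3\ell}-u_{3j}},$$
and $eH(u)e$ is its spherical subalgebra.

Let $\widehat L$ be the lattice of integer vectors $\gamma=(\gamma_{kj})$ for which $|\gamma|=\sum_j\gamma_{kj}$ is independent of $k$. Give it the form
$$\gamma^2=\sum_{k,j}\gamma_{kj}^2-|\gamma|^2=\sum_{k,j}\big(\gamma_{kj}-|\gamma|/d_k\big)^2. \tag{1}$$
This is the affine root lattice of type $E_n$. Its simple roots are $\varepsilon_{11}+\varepsilon_{21}+\varepsilon_{31}$ and the $\varepsilon_{k,j+1}-\varepsilon_{kj}$. Its null root $\delta$ has $\delta_{kj}=\ell/d_k$. The sublattice $L=\{\gamma_{3\ell}=0\}$ is the root lattice $E_n$, and $\widehat L=L\oplus\mathbb Z\delta$. Let $W$ be the Weyl group of $L$, and write $u^\gamma=\prod u_{kj}^{\gamma_{kj}}$.

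**Theorem 1.** *Let $Y$ be a del Pezzo surface of degree $d\le3$ and $D$ an irreducible nodal anticanonical curve. There is an isometric identification of $L$ with $D^\perp\subset\operatorname{Pic}Y$ (with the sign of the intersection form reversed) such that, for every $u$ for which $e$ is defined,*
$$eH(u)e\;\cong\;A_{v,t}\qquad\text{whenever } v^2=u^\delta\ \text{ and }\ t^\lambda=u^\lambda\ \text{ for all }\lambda\in L .$$
*If $v$ is not a root of unity, every $A_{v,t}$ is isomorphic to some $eH(u)e$.*

The isomorphism requires no genericity assumption and no completion, and it holds at roots of unity. It describes the quantum mirror without Gromov–Witten invariants. It also gives the spherical algebras theta bases whose structure constants are determined by higher genus curve counts.

The proof uses the following general theorem.

**Theorem 2.** *Let $(Y,D)$ be any positive Looijenga pair, $\epsilon$ a root of unity of odd order $N$, and $t\in T_Y$.*

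1. *The centre of $A_{\epsilon,t}$ is $\bigoplus_p\mathbb C\,\vartheta_{Np}$. The map $\vartheta_p\mapsto\vartheta_{Np}$ identifies it with $A_{1,t^N}$.*
2. *Over its centre, $A_{\epsilon,t}$ is a maximal Cohen–Macaulay module of rank $N^2$. It is an Azumaya algebra over the whole smooth locus of $X_{t^N}$.*

Our last result answers the question raised at the end of [B1, §5.4].

**Theorem 3.** *For every Looijenga pair, $J_{\min}^\hbar=J_{\min}$. If the pair is not positive, both ideals equal the radical of $(t^{[D]})$.*

### 1.3. Method

We do not compute the scattering diagram. We show that both algebras in Theorem 1 satisfy two simple axioms (§5), which make a suitable notion of isomorphism a closed condition in families (§4). A dimension count matches the two families generically (§6). Small representations at roots of unity then determine the matching (§7). The proof does not give an explicit formula for the isomorphism.

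The cancellation in Step 1 of §3 is the mechanism of Mandel's quantum Frobenius theorem. Finding Azumaya loci through symplectic leaves is the method of [BG], applied to cluster algebras in [MNTY]. The use of negative-weight deformations in §6 follows Pinkham and Looijenga and, in the noncommutative setting, [EG, R]. We use none of the computer-assisted results of [EOR].

## 2. Quoted results

A quantum torus has multiplication $z^mz^{m'}=v^{\langle m,m'\rangle}z^{m+m'}$. Throughout, $q=v^2$.

**(Q1) Broken lines** [B1, §§3.6, 3.8, 4.2]. A broken line of charge $p$ comes from infinity carrying $z^p$. While it carries a multiple of $z^m$, its velocity is $-m$. On crossing the ray dual to $D_j$ it acquires a positive power of $t^{[D_j]}$. On crossing a wall, its monomial is replaced by a term of the image of that monomial under the wall-crossing automorphism.

Walls are rays from the origin. Their monomials $t^\beta z^m$ have $m$ pointing towards the origin, $\beta\in NE(Y)$, and $\beta\cdot D_j\ge0$ for all $j$ with at least one strict inequality.

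Let $\vartheta_p(Q)$ be the sum of the final monomials of the broken lines of charge $p$ ending at $Q$. The coefficient of $t^\beta\vartheta_r$ in $\vartheta_p\vartheta_{p'}$ equals that of $t^\beta z^r$ in $\vartheta_p(Q)\vartheta_{p'}(Q)$, for generic $Q$ close enough to $r$.

**(Q2) Integrality** ([B2], as stated in [B1, §5.5]). Each wall-crossing automorphism is conjugation by a product of integer powers of series
$$\mathbb E(x)=\exp\sum_{k\ge1}\frac{x^k}{k(v^k-v^{-k})},\qquad x=\pm v^jt^\beta z^m .$$
There are finitely many factors for each $\beta$.

**(Q3) Gradings** [B1, §§5.1–5.3]. For any integers $a_j$, the algebra $A$ is graded. The weight of $t^\beta$ is $\beta\cdot\sum a_jD_j$. The weight of $\vartheta_p$ is the value at $p$ of the piecewise linear function equal to $a_j$ on the generator of the $j$-th ray.

If $D$ has at least three components, the fibre over the vertex of $\operatorname{Spec}R$ has the following product: $\vartheta_p\vartheta_{p'}=v^{\langle p,p'\rangle}\vartheta_{p+p'}$ if $p,p'$ lie in a common cone, and $0$ otherwise. For a corner blow-up $\pi$, the fibre of the mirror of $Y$ at $t$ is the fibre of the mirror of the blow-up at $t\circ\pi_*$.

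**(Q4) The classical family.** For a positive pair, the mirror family is flat with reduced Gorenstein fibres and smooth generic fibre [GHK1]. The fibres $X_t$, $t\in T_Y$, are irreducible and normal. They compactify to pairs with du Val singularities deformation equivalent to $(Y,D)$, and the marked period map is an automorphism of the variety $T_Y$ [LZ]. Such a surface is singular exactly when its period is trivial on a root [GHK2, §3].

**(Q5) Hecke algebras** [EOR, Theorems 3.3 and 3.5, §5]. Put $\zeta=e^{2\pi i/\ell}$, $\Lambda=\mathbb Z[\zeta]$ and $G=\Lambda\rtimes\mu_\ell$.

* At $u_{kj}=e^{2\pi ij/d_k}$ one has $H(u)=\mathbb C[G]$, and the family is formally flat at this point.
* At $u_{kj}=\lambda_ke^{2\pi ij/d_k}$, the algebra $H(u)$ is the crossed product of a quantum torus by $\mu_\ell$. If $u^\delta$ is not a root of unity, the family, taken modulo rescaling of the $T_k$, is its universal formal deformation.
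* If $u^\delta$ is a root of unity, $H(u)$ satisfies a polynomial identity. Its simple modules are therefore finite dimensional.

**(Q6) Rigid local systems.** Suppose $u_{k1},\dots,u_{kd_k}$ are distinct for each $k$. A finite-dimensional $H(u)$-module has a vector $\gamma\in\widehat L$ of eigenvalue multiplicities, and taking determinants gives $u^\gamma=1$. If the module is simple, then $\gamma^2\le2$ [K, §1.1].

Conversely, let $\gamma$ be a positive real root with all $\gamma_{kj}\ge0$ and $u^\gamma=1$. Suppose it is not a sum of two or more positive roots on which $u$ is trivial. Then a simple module with multiplicities $\gamma$ exists [CBS, Theorem 1.1].

**(Q7) Poisson orders** [BG, §2.2 and Theorem 4.2]. Let $E$ be the fibre at $v=\epsilon$ of a free $\mathbb C[v^{\pm1}]$-algebra. Suppose $E$ is finite over a finitely generated central subalgebra $Z$ that is closed under the bracket induced by $[\ ,\ ]/(v-\epsilon)$. Then the fibres of $E$ along any symplectic leaf of $\operatorname{Spec}Z$ are isomorphic algebras.

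## 3. Proof of Theorem 2

By corner blow-ups and deformation invariance, assume that $D$ has at least three components and supports an ample divisor $\sum a_jD_j$ with all $a_j>0$. Choose $P$ so that this divisor is positive on $P\setminus0$. Then (Q3) gives a positive grading. The associated $\mathbb G_m$-actions contract the base and the classical total space to their vertices.

**Step 1: Frobenius.** Let $\mathrm{Fr}$ multiply all exponents of $t$ and $z$ by $N$. If $xz^a=q^sz^ax$ with $s\ge0$, then
$$\mathbb E(x)\,z^a\,\mathbb E(x)^{-1}=z^a\prod_{i=1}^s(1-v^{2i-1}x)^{-1}.$$
For $s<0$ there are $|s|$ consecutive factors with exponent $+1$ instead.

If $a=Na'$, then $s=Ns'$, and at $v=\epsilon$ the product is $(1-x^N)^{-s'}$. Since $N$ is odd, $x^N=\mathrm{Fr}(x|_{v=1})$. By (Q2), the nonzero broken lines of charge $Np$ at $v=\epsilon$ are therefore the classical broken lines of charge $p$, with $\mathrm{Fr}$ applied to their monomials. Thus
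$$\vartheta_{Np}(Q)\equiv\mathrm{Fr}\big(\vartheta_p(Q)|_{v=1}\big)\pmod{v-\epsilon}. \tag{2}$$

The right side is central modulo $v-\epsilon$. By (Q1), $Z=\bigoplus R\,\vartheta_{Np}$ is a central subalgebra of $A_\epsilon$, isomorphic to the pullback of the classical mirror algebra under $t\mapsto t^N$.

The error terms in (2) do not affect commutators modulo $(v-\epsilon)^2$. Also
$$[z^{Na},z^{Nb}]/(v-\epsilon)\equiv2N^2\epsilon^{-1}\langle a,b\rangle z^{N(a+b)} \pmod{v-\epsilon}.$$
Hence $Z$ is closed under the bracket of (Q7), and this bracket is a nonzero constant times the classical Poisson bracket.

**Step 2: the bracket is symplectic on the smooth locus of each fibre.** On the smooth locus of the classical family, the bracket is a section of the inverse of the relative dualizing sheaf. By (Q4), that sheaf is invertible, the total space is Cohen–Macaulay, and the non-smooth locus has codimension at least two. So the section extends.

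The central fibre is a cycle of coordinate planes, and its dualizing sheaf is generated by $d\log z_1\wedge d\log z_2$. By (Q3), our section is a nonzero multiple of the inverse of this form. Its zero locus is thus closed, $\mathbb G_m$-stable and misses the vertex, so it is empty.

**Step 3: finiteness.** As a module over the central fibre of $Z$, the central fibre of $A_\epsilon$ coincides with its commutative counterpart, because $\epsilon^N=1$. It is therefore finite and maximal Cohen–Macaulay. By graded Nakayama, $A_\epsilon$ is finite over $Z$.

The weights of the $\vartheta_p$ filter $A_{\epsilon,t}$, with associated graded algebra the central fibre. Lift a homogeneous system of parameters from $\operatorname{gr}Z_t$. Then $A_{\epsilon,t}$ is finite and free over the resulting polynomial subring of $Z_t$. So it is maximal Cohen–Macaulay, and in particular torsion-free over the domain $Z_t$.

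**Step 4: the Azumaya locus.** The locus in $\operatorname{Spec}Z$ where $A_\epsilon$ is Azumaya of rank $N^2$ is open and $\mathbb G_m$-stable. It contains the open tori of the central fibre: there the fibre is a quantum torus, and $A_\epsilon$ is locally free by the fibrewise flatness criterion.

Its image in $\operatorname{Spec}R$ is open, stable and contains the vertex, so it is all of $\operatorname{Spec}R$. Hence $A_{\epsilon,t}$ is generically Azumaya of rank $N^2$ over $Z_t$, for every $t$. By Step 2 the smooth locus of $X_{t^N}$ is a single symplectic leaf. By (Q7), $A_{\epsilon,t}$ is Azumaya on all of it.

By torsion-freeness, the centre of $A_{\epsilon,t}$ is a finite birational extension of the normal domain $Z_t$. It therefore equals $Z_t$. ∎

## 4. Polygonal algebras

In §§4–7, the integers $d,\ell,n$ and the pair $(Y,D)$ are as in Theorem 1. Normalize the skew form on $\Lambda=\mathbb Z[\zeta]$ by $\langle1,\zeta\rangle=1$.

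A *sector* is a closed cone $\sigma\subset\mathbb C$ of angle $2\pi/\ell$. Let $\nu_\sigma$ be the $\mu_\ell$-invariant function that is linear on $\sigma$ and equals $1$ at the two points of modulus $\sqrt d$ on $\partial\sigma$. It is convex, and its unit ball is a regular $\ell$-gon. A *gauge* is either some $\nu_\sigma$ or the Euclidean norm.

**Definition.** Let $k$ be a commutative $\mathbb C[v^{\pm1}]$-algebra. A *polygonal algebra* over $k$ is a $k$-algebra $E$ with a basis $\theta_p$, $p\in\Lambda/\mu_\ell$, such that $\theta_0=1$ and the following hold.

**(P1)** For every gauge $\nu$, the product $\theta_p\theta_{p'}$ involves only $\theta_r$ with $\nu(r)\le\nu(p)+\nu(p')$.

**(P2)** If $p,p'$ lie in the interior of a sector $\sigma$, then
$$\theta_p\theta_{p'}=c(p,p')\,\theta_{p+p'}+(\text{terms of smaller }\nu_\sigma),$$
where $c(p,p')\in k^\times$ and $c(p,p')=q^{\langle p,p'\rangle}c(p',p)$.

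In particular, if $p,p'$ make an angle less than $2\pi/\ell$, the coefficient of $\theta_{p+p'}$ in $\theta_p\theta_{p'}$ is a unit.

### 4.1. The associated graded algebra

We have $\zeta+\zeta^{-1}=2-d$. Put
$$\xi=1-\zeta,\qquad \xi'=\zeta\xi=\xi+d\zeta .$$
Let $\sigma_0$ be the sector spanned by $\xi,\xi'$, and put $\deg=\nu_{\sigma_0}$. The lattice points of $\sigma_0$ of degree $m$ are the $m\xi+i\zeta$ with $0\le i\le dm$. In this section "interior" refers to $\sigma_0$. We filter polygonal algebras by $\deg$.

In the quantum torus $\mathbb T$ of $\Lambda$, let $I$ be the span of the interior monomials, and put
$$y=z^\xi+z^{\xi'},\qquad \mathcal C=I\oplus k[y].$$
This graded algebra is generated in degrees at most $3$. Indeed, let $p=m\xi+i\zeta$ with $m\ge4$. If $2\le i\le dm-2$, then $p$ is a sum of two interior points. If $i=1$, then $yz^{p-\xi}$ is a combination of $z^p$ and $z^{p+d\zeta}$ with unit coefficients. The case $i=dm-1$ is symmetric.

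A *trivialization* of $E$ is a graded isomorphism $\operatorname{gr}E\to\mathcal C$ sending each interior $\theta_p$ to a unit multiple of $z^p$.

**Lemma 4.** *Trivializations exist étale locally on $\operatorname{Spec}k$. They form a torsor under $\mathbb G_m\times\mu_d$, with $\mathbb G_m$ acting through the grading.*

*Proof.* Let $I'\subset\operatorname{gr}E$ be the span of the interior $\theta_p$. For interior $p$ we have $|p|<\deg(p)\,|\xi|$. So (P1) for the Euclidean norm shows that $I'$ is a two-sided ideal. By (P2), $\operatorname{gr}E=I'\oplus k[\theta_\xi]$.

The function $c(p,p')v^{-\langle p,p'\rangle}$ is a symmetric cocycle on the semigroup of interior points. It defines a commutative cancellative semigroup. The group completion of this semigroup is an abelian extension of $\Lambda$ by $k^\times$, and so it splits. After rescaling the $\theta_p$, we may therefore identify $I'=I$.

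For $f\in\operatorname{gr}E$ and interior $p$, put $\iota(f)=(fz^p)z^{-p}\in\mathbb T$. By associativity, $p$ and $p+p'$ give the same value, so $\iota(f)$ is independent of $p$. Thus $fg=\iota(f)g$ for all $g\in I$, and $\iota$ is a graded homomorphism.

Since $\iota(f)I\subset I$, the support of $\iota(f)$ lies in $\sigma_0$: to see this, multiply by monomials at lattice distance one from either boundary ray. Hence
$$\iota(\theta_\xi)\in az^\xi+bz^{\xi'}+I .$$
Up to units, $a$ and $b$ are the coefficients of $\theta_{\xi+p}$ and $\theta_{\xi'+p}$ in $\theta_\xi\theta_p=\theta_{\xi'}\theta_p$. They are therefore units.

So $\iota$ is an isomorphism onto $I\oplus k[az^\xi+bz^{\xi'}]$. After extracting a $d$-th root of $b/a$, a character of $\Lambda$ carries this algebra to $\mathcal C$. Two trivializations differ by a character $\chi$ with $\chi(\xi)=\chi(\xi')$, that is, with $\chi(\zeta)^d=1$. ∎

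**Lemma 5.** *Over a field, $\mathcal C$ has no nonzero derivation of negative degree. If $v=1$, it has no nonzero skew biderivation of negative degree.*

*Proof.* The algebra $\mathbb T$ is the Ore localization of $\mathcal C$ at the interior monomials. So a derivation $\partial$ extends to $\mathbb T$, where it is a finite sum of derivations $\partial_r$ of weights $r\in\Lambda$. We claim that all these weights lie in $\sigma_0$.

Let $\lambda$ be the primitive integral linear form that vanishes on $\xi$ and is positive on $\xi'$. Suppose $\lambda(r)<0$. Take $p$ of large degree with $\lambda(p)=1$. The support of $\partial z^p$ is within bounded distance of $p$, so it misses the ray through $\xi'$. Since $\partial z^p\in\mathcal C$, this forces $\partial z^p\in I$. As $\lambda(p+r)\le0$, we get $\partial_rz^p=0$. Such $p$ generate $\Lambda$, so $\partial_r=0$. The other ray is symmetric. This proves the claim and the first assertion.

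At $v=1$, a skew biderivation has the form $\{z^p,z^{p'}\}=\langle p,p'\rangle Fz^{p+p'}$ with $F\in\mathbb T$. Suppose $F\neq0$ has negative degree. By symmetry we may assume that the minimum of $\lambda$ on the support of $F$ is negative, and is attained at $r$. Then the derivation $\{y,\cdot\}$ has a nonzero component of weight $r+\xi\notin\sigma_0$. This contradicts the claim. ∎

**Lemma 6.** *For a polygonal algebra $E$ over a field, no filtered isomorphism $E\to\mathcal C$ induces a trivialization.*

*Proof.* Such an isomorphism would give a homomorphism $\psi:E\to\mathcal C/I=k[y]$. It would satisfy $\deg\psi(\theta_{j\xi})=j$, and $\deg\psi(\theta_p)<\deg p$ for interior $p$.

For large $m$, consider the interior points
$$p_1=m\xi+\zeta,\quad p_2=m\xi'-\zeta,\quad r_1=\xi+\xi',\quad r_2=(m-1)(\xi+\xi').$$
The point $p_1+p_2=r_1+r_2$ has degree $2m$. By (P2), there is a scalar $c$ such that
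$$f=\theta_{p_1}\theta_{p_2}-c\,\theta_{r_1}\theta_{r_2}$$
has degree at most $2m-1$.

The vectors $p_1$ and $\zeta^{-1}p_2=m\xi-1$ are nearly parallel and have sum $(2m-1)\xi$. So $\theta_{(2m-1)\xi}$ occurs in the first product. By (P1) it does not occur in the second, because
$$|r_1|+|r_2|=2m\cos(\pi/\ell)\,|\xi|<(2m-1)|\xi| .$$
Hence $\deg\psi(f)=2m-1$. But the image of each of the two products has degree at most $2m-2$, a contradiction. ∎

### 4.2. Isomorphism is a closed condition

A filtered isomorphism of polygonal algebras is *strict* if its associated graded map sends each interior $\theta_p$ to a unit multiple of $\theta_p$.

**Proposition 7.** *Let $E,E'$ be polygonal algebras over a finitely generated $\mathbb C[v^{\pm1}]$-algebra $k$. The scheme of strict isomorphisms $E\to E'$ is finite over $\operatorname{Spec}k$.*

*Proof.* An isomorphism and its inverse are determined by their matrices in degrees at most $3$, which are subject to polynomial equations. So the scheme is affine of finite type, and it suffices to check the valuative criterion of properness.

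Let $V$ be a discrete valuation ring over $k$, and let $\phi$ be a strict isomorphism over its fraction field. We must show that $\phi(E_V)=E'_V$. We may pass to finite extensions of the fraction field. By Lemma 4, there are then trivializations over $V$ in which $\operatorname{gr}\phi$ is multiplication by $s^m$ in degree $m$, for some $s$. Replacing $\phi$ by its inverse if necessary, assume $s\in V$.

Let $E_m$ be the $V$-span of the $\theta_p$ of degree $m$. For $0\ne b\in V$, put $E(b)=\bigoplus b^mE_m$. This is a subalgebra, and dividing by $b^m$ identifies its associated graded algebra with $\mathcal C$. If $b$ is not a unit, the special fibre of $E(b)$ is the graded algebra $\mathcal C$ itself. Define $E'(b)$ likewise.

Let $\phi_{mm'}$ be the component of $\phi$ from degree $m$ to degree $m'$. The inclusion $\phi(E(b))\subset E'(bs)$ holds exactly when the maps
$$b^{m-m'}s^{-m'}\phi_{mm'},\qquad m'<m\le3, \tag{3}$$
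are integral. After a ramified extension, choose $b$ whose valuation is the least nonnegative rational number for which this holds. Then $\phi:E(b)\to E'(bs)$ induces the identity of $\mathcal C$, so it is an isomorphism.

Suppose $b$ is not a unit. By minimality, one of the maps (3) has nonzero reduction. On the special fibre we get a filtered automorphism of $\mathcal C$ that is not the identity but has associated graded map the identity. Its first nonzero lower component is a derivation of negative degree, contrary to Lemma 5.

So $b$ is a unit and $\phi(E_V)=E'(s)$. By Lemma 6 applied to the special fibre, $s$ is also a unit. ∎

## 5. Both families are polygonal

### 5.1. The quantum mirror

**Proposition 8.** *Over $\mathbb C[T_Y][v^{\pm1}]$, the algebra $A$ with its theta basis is polygonal.*

*Proof.* The tropicalization has one ray and one unimodular two-dimensional cone. Three consecutive lifts of the generator of the ray satisfy $m_-+m_+=(2-d)m$; one checks this by blowing up the node. Hence $B=\mathbb C/\mu_\ell$ and $B(\mathbb Z)=\Lambda/\mu_\ell$, compatibly with orientations.

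Lift a broken line $\gamma$ of charge $p$ to $\mathbb C\setminus0$, and let $\nu$ be a gauge. The function $\nu\circ\gamma$ is convex on straight pieces. At a bend, the velocity changes by a positive multiple of the position vector, so the slope of $\nu\circ\gamma$ strictly increases. The slope at $-\infty$ is $-\nu(p)$. Thus the final exponent $m$ at the endpoint $Q$ satisfies
$$d\nu_Q(m)\le\nu(p).$$
Add these inequalities for the two broken lines in (Q1), and let $Q$ tend to $r$. This gives (P1).

Now let $\nu=\nu_\sigma$, with $p,p'$ in the interior of $\sigma$, and choose the lift of $Q$ in $\sigma$. Equality forces both lines to be straight and to stay in $\sigma$. There is exactly one such pair of lines. It has $r=p+p'$ and contributes $v^{\langle p,p'\rangle}$ times a power of $t^{[D]}$ that is symmetric in $p,p'$. This gives (P2). ∎

### 5.2. The spherical algebra

**Proposition 9.** *Over the ring of parameters $u$ for which $e$ is defined, with $v=\sqrt{u^\delta}$ adjoined, $eHe$ is polygonal.*

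*Proof.* Let $\Sigma\subset\mathbb C$ be the set of rotation centres of $G$. It consists of three $G$-orbits, with stabilizers of orders $d_1,d_2,d_3$. The third orbit is $\Lambda$, and the $k$-th is a union of $\ell/d_k$ orbits of $\Lambda$.

The fundamental group of $(\mathbb C\setminus\Sigma)/G$, based at a small $x_0>0$, is $\langle T_1,T_2,T_3\mid T_1T_2T_3=1\rangle$. Here the $T_k$ are anticlockwise loops about the punctures, and $T_3$ is the arc from $x_0$ to $\zeta x_0$. Its elements are homotopy classes of paths in $\mathbb C\setminus\Sigma$ from $x_0$ to $Gx_0$. They are multiplied from left to right, by concatenating with the appropriate $G$-translate.

A *route* is a polygonal path from $0$ to a point of $\Lambda$ that meets $\Sigma$ only at vertices, together with a detour along a small circle at each vertex in $\Sigma$. The first detour starts at $x_0$ and the last ends in $Gx_0$. At an inner vertex, the detour sweeps out a signed angle $\phi\in\mathbb R$ from the incoming edge to the outgoing edge. Thus $\phi=\pm\pi$ means passing straight on, on one side or the other.

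Every element of the fundamental group is represented by a route. For a gauge $\nu$, the *$\nu$-length* of a route is the sum of $\nu$ over its edge vectors. It is additive under multiplication. We use two moves.

*Turning.* At an inner vertex of order $d_k$ of a route $c$, add $2\pi j/d_k$ to $\phi$ and rotate the rest of the route accordingly. Call the result $c[j]$. It has the same $\nu$-length as $c$, and $c[j]=g^jc$ for a conjugate $g$ of $T_k$. If $\prod_j(x-u_{kj})=\sum_j a_{kj}x^j$, then in $H$
$$\sum_{j=0}^{d_k}a_{kj}\,c[j]=0. \tag{4}$$
The two extreme coefficients are units.

*Shortcut.* Let $a,b,c$ be consecutive vertices, where either $b\notin\Sigma$ or the angle at $b$ satisfies $|\phi|<\pi$. Take the convex hull of $a$, $c$ and the points of $\Sigma\setminus\{b\}$ in the triangle $abc$. Replace the two edges at $b$ by the part of the boundary of this hull that faces $b$. If the triangle is degenerate, simply delete $b$ and cancel any backtracking.

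With suitable detours, a shortcut preserves the homotopy class. The new edges are nonnegative combinations of $b-a$ and $c-b$, and the coefficients of each of these two vectors sum to one. By convexity, no $\nu$-length increases. If $b\in\Sigma$, the Euclidean length strictly decreases.

**A basis.** Given a route, first use shortcuts to remove the vertices outside $\Sigma$. The possible Euclidean lengths now form a discrete set. Use (4) to bring every inner angle into $(-\pi,\pi]$, and take a shortcut wherever an angle is not $\pi$. By induction on Euclidean length, every route is a linear combination of *straight* routes, meaning routes with all inner angles equal to $\pi$. None of them has greater $\nu$-length than the original.

Choose one straight route $s_p$ for each nonzero $p\in\Lambda/\mu_\ell$. The others differ from it by powers of $T_3$ at the two ends. So $H$ is spanned by
$$T_3^i,\qquad T_3^is_pT_3^j\qquad(0\le i,j<\ell).$$
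These elements map bijectively to $G$. By the formal flatness in (Q5), they are linearly independent over $\mathbb C[u_{kj}^{\pm1}]$. Consequently $\theta_0=e$ and the $\theta_p=es_pe$ form a basis of $eHe$, and (P1) holds.

**Leading terms.** Fix a sector $\sigma$, and work modulo routes of smaller $\nu_\sigma$-length. We use the following observation.

(∗) If the two edges at a vertex point into the interiors of different $\mu_\ell$-translates of $\sigma$, and $|\phi|<\pi$ there, then the route is of lower order. Indeed, cutting the corner strictly shortens it.

Call a route *monotone* if all its edges point into the interior of $\sigma$ and it has no inner vertex in $\Sigma$. Fix a branch of $\arg$ on $\sigma$, and normalize the end detours of monotone routes as follows. The first runs from argument $0$ to the argument of the first edge. The last runs from $\pi$ plus the argument of the last edge back to $0$.

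Two monotone routes with the same endpoint are joined by a homotopy of monotone paths that crosses points of $\Sigma$ one at a time. At a crossing, the routes on the two sides have angles $-\pi+\tau$ and $\pi+\tau$ with $|\tau|<2\pi/\ell$. These are $c[0]$ and $c[d_k]$ in (4). All intermediate terms are of lower order by (∗). Therefore
$$c[d_k]\equiv\kappa_k\,c[0],\qquad \kappa_k=(-1)^{d_k-1}\prod_ju_{kj}. \tag{5}$$
In particular, any monotone route $c_p$ to $p$ satisfies $ec_pe\equiv(\text{unit})\,\theta_p$.

Write $e=\sum_{j=0}^{\ell-1}e_jT_3^j$. The coefficient $e_0$ is a unit. For $p,p'$ in the interior of $\sigma$, the route $c_pT_3^jc_{p'}$ has angle $-\pi+\tau+2\pi j/\ell$ at the junction. For $0<j<\ell$ it is of lower order by (∗). For $j=0$ it can be perturbed to a monotone route. Hence
$$(ec_pe)(ec_{p'}e)\equiv e_0\,e\,c_pc_{p'}\,e\equiv(\text{unit})\,\theta_{p+p'} .$$

It remains to compare $c_pc_{p'}$ with $c_{p'}c_p$. The loop they form projects to a commutator in $\mathbb C/\Lambda$. The sum of its winding numbers over a $\Lambda$-orbit is the degree of the induced map of tori, which is $\langle p,p'\rangle$. By (5), the ratio of the two routes is
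$$\Big(\prod_k\kappa_k^{\ell/d_k}\Big)^{\langle p,p'\rangle}=(u^\delta)^{\langle p,p'\rangle}.$$
The signs cancel because $\sum_k(d_k-1)\ell/d_k=2\ell$. This proves (P2). ∎

## 6. The two families agree generically

Choose any isometry $L\cong D^\perp$; we correct it in §7. Put $\mathcal T=\operatorname{Hom}(L,\mathbb C^*)$ and $\mathcal P=\mathbb C^*\times\mathcal T$. The only $W$-fixed point of $\mathcal T$ is $1$. Indeed, a fixed character takes the same value on all roots, and some root is a sum of two roots.

By (Q3), $A_{v,t}$ depends only on $t|_L$, up to rescaling its basis. Likewise, $H(u)$ depends only on $u|_{\widehat L}$, up to rescaling the $T_k$. After choosing splittings of the lattices, we obtain two polygonal families:

* the algebras $A_{v,t}$, over $\mathcal P$;
* the algebras $S_{v,t}=eH(u)e$, where $u^\delta=v^2$ and $u|_L=t$, over the affine open set $\mathcal P^\circ\subset\mathcal P$ on which $e$ is defined.

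**Lemma 10.**

1. *We have $A_{v,t}\cong A_{v,wt}$ for $w\in W$.*
2. *The surface $X_t$ is singular exactly when $t^\alpha=1$ for a root $\alpha$.*
3. *A smooth $X_t$ is isomorphic to $X_{t'}$ for only countably many $t'\in\mathcal T$.*

*Proof.* The group $W$ lies in the monodromy group of $(Y,D)$ [GHK2, §2]. It fixes $[D]$, and log Gromov–Witten invariants are deformation invariant. So $W$ preserves the structure constants, which proves (1).

By (Q4), the discriminant in $\mathcal T$ is the image of $\bigcup_\alpha\{t^\alpha=1\}$ under a lattice automorphism followed by a translation. By (1) it is $W$-stable. The unique common point of its components is then $W$-fixed, so the translation is trivial. The transformed root system is $W$-stable, so its quadratic form is $W$-invariant. This form has the same discriminant as the original one, so the two are equal. This proves (2).

The mixed Hodge structure on $H^2(X_t)$ determines the period up to automorphisms of the lattice. So (Q4) gives (3). ∎

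Let $\mathcal Z\subset\mathcal P^\circ\times\mathcal T$ be the set of $(v,t,t')$ for which $S_{v,t}$ and $A_{v,t'}$ are strictly isomorphic. By Proposition 7, **$\mathcal Z$ is closed**.

**Proposition 11.** *The set $\mathcal Z$ contains an irreducible subvariety of dimension $n+1$ that dominates $\mathcal P$ under both $(v,t)$ and $(v,t')$.*

*Proof.* **Step 1: framings.** At $v=1$, the algebra $\mathcal C$ is the section ring of a line bundle of degree $d$ on a nodal cubic. It is therefore a hypersurface ring $\mathbb C[x_1,x_2,x_3]/(F)$ with $\deg F=\ell$. The degrees of the generators are in the table below.

Let $\mathcal O=\mathbb C[v]_{(v-1)}$. Lift the $x_i$ to homogeneous elements of $\mathcal C_{\mathcal O}$. By graded Nakayama, $\mathcal C_{\mathcal O}=\mathcal O\langle x_1,x_2,x_3\rangle/J$. The ideal $J$ is generated by homogeneous lifts $\rho_1,\rho_2,\rho_3$ of the commutators and a homogeneous lift $\rho_4$ of $F$. Fix monomials that form a basis of $\mathcal C_{\mathcal O}$.

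A *framing* of a polygonal algebra $E$ over an $\mathcal O$-algebra is a trivialization together with lifts of the $x_i$ to $E$. The fixed monomials in these lifts form a basis of $E$. The algebra is then presented by relations
$$\rho_i=f_i\qquad(i=1,\dots,4),$$
where $f_i$ is a combination of basis monomials of lower degree. In particular, $f_4$ is a point of the affine space $\Pi=\mathcal C_{<\ell}$.

By Lemma 4, framings form a smooth scheme over the base, of relative dimension $1+g$, where $g=\sum_i\operatorname{rank}\mathcal C_{<\deg x_i}$. Since $\mathcal C_m$ has rank $dm$ for $m\ge1$, we get:

| $d$ | degrees of the $x_i$ | $n$ | $g$ | $\dim\Pi$ |
|---|---|---|---|---|
| 3 | 1, 1, 1 | 6 | 3 | 10 |
| 2 | 1, 1, 2 | 7 | 5 | 13 |
| 1 | 1, 2, 3 | 8 | 7 | 16 |

In each case $\dim\Pi=n+1+g$. So the schemes $\mathcal F_A$ and $\mathcal F_S$ of framed members of our two families are smooth over $\mathcal O$, of the same relative dimension as $\Pi$.

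**Step 2: over a field containing $\mathbb C(v)$, the element $f_4$ determines $f_1,f_2,f_3$.** Take two framed algebras with the same $f_4$. Let $\pi,\pi'$ be the linear maps on the free algebra that express an element in the monomial basis of each. Write $\pi=\sum_j\pi_j$, where $\pi_j$ lowers degree by $j$, and similarly for $\pi'$.

Suppose $\pi\ne\pi'$. Let $j\ge1$ be minimal such that $\phi=\pi_j-\pi_j'$ is nonzero. Since $\phi$ kills the basis monomials, $\phi|_J\neq0$. Compare the components of degree $-j$ in the identity $\pi(afb)=\pi(a\,\pi(f)\,b)$ and in its analogue for $\pi'$. This gives
$$\phi(afb)=a\,\phi(f)\,b\quad\text{in }\mathcal C,\qquad f\in J .$$
So $\phi:J\to\mathcal C$ is a nonzero bimodule map of degree $-j$ with $\phi(\rho_4)=0$.

Such maps are the solutions of a linear system over $\mathcal O$ in the finitely many coefficients of $\phi(\rho_1),\phi(\rho_2),\phi(\rho_3)$. A nonzero solution can thus be chosen over $\mathcal O$, with nonzero reduction at $v=1$.

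For this reduction, $(f,h)\mapsto\phi([\tilde f,\tilde h])$ is independent of the lifts $\tilde f,\tilde h$ to the free algebra, because $\mathcal C$ is commutative at $v=1$. It is a nonzero skew biderivation of degree $-j$. This contradicts Lemma 5.

**Step 3: $\mathcal F_A\to\Pi$ is dominant.** At $v=1$ the algebras are commutative, so again $f_4$ determines the framed algebra. On the open set where $X_t$ is smooth, the fibres of the map are countable, by Lemma 10(3) and the finiteness of strict automorphism groups. The map is therefore étale at some point of the special fibre. Hence it is dominant over $K=\overline{\mathbb C(v)}$.

**Step 4: $\mathcal F_S\to\Pi$ is dominant over $K$.** Suppose not. Then every fibre has positive dimension at each of its points. Take a framed point over the parameter $t_0$ at which $H$ is the crossed product in (Q5). There is a nonconstant formal arc through this point in its fibre. By Step 2, the deformation of $eHe$ along the arc is trivial.

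The crossed product is simple, since the quantum torus is simple and $\mu_\ell$ acts by outer automorphisms. So $e$ is a full idempotent. By Morita equivalence, the formal deformation of $H$ along the arc is also trivial. The field $K$ is abstractly isomorphic to $\mathbb C$, so the universality in (Q5) applies and shows that the arc lies over $t_0$.

The arc therefore consists of framings of one algebra with the same relations. By Proposition 7 there are only finitely many of these. This is a contradiction.

**Step 5.** Take preimages in $\mathcal F_S$ and $\mathcal F_A$ of a geometric generic point of $\Pi$. By equality of dimensions, they lie over generic points of $\mathcal P$. By Step 2 the two algebras are strictly isomorphic. So an irreducible subvariety of $\mathcal Z$ dominates both factors. If its dimension exceeds $n+1$, cut it by general hyperplanes through a point at which both projections are submersive. ∎

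## 7. Matching the parameters

### 7.1. Small representations

In the next two lemmas, $v$ is a root of unity of prime order $N\ge11$. Call $t$ *regular* if $u_{k1},\dots,u_{kd_k}$ are distinct for each $k$. The non-regular points lie on hypersurfaces $t^\alpha=c$, where $\alpha$ is a root of $L$ and $c\in\{1,q,q^{-1}\}$. Each hypersurface $t^\alpha=c$ is irreducible, because roots are primitive in $L$.

**Lemma 12.** *Let $2\le m\le N-2$.*

1. *For each root $\alpha\in L$ and very general $t$ with $t^\alpha=q^{-m}$, the algebra $S_{v,t}$ has a simple module of dimension $m$.*
2. *If $t$ is regular and $S_{v,t}$ has a simple module of dimension $m$, then $t^\alpha=q^{-m}$ for some root $\alpha\in L$.*

*Proof.* The simple $eHe$-modules are the nonzero modules $eM$ with $M$ a simple $H$-module. By (Q5), $M$ is finite dimensional. If it has multiplicity vector $\gamma$, then $\dim eM=\gamma_{3\ell}$.

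For (2), write $\gamma=\alpha+m\delta$ with $\alpha\in L$. By (Q6), $t^\alpha q^m=1$ and $\alpha^2\le2$. Since $q^m\neq1$, we have $\alpha\ne0$. So $\alpha$ is a root.

For (1), note that $t$ is regular, and put $\gamma=\alpha+m\delta$. This is a positive real root with $u^\gamma=1$. By equation (1), every $\gamma_{kj}$ is within $\sqrt2$ of $|\gamma|/d_k$. Hence $|\gamma|/\ell\ge2-\sqrt2$, and so $\gamma_{kj}\ge2-2\sqrt2>-1$. Thus all $\gamma_{kj}\ge0$.

For very general $t$, the roots on which $u$ is trivial lie in $\pm\gamma+N\mathbb Z\delta$ or in $N\mathbb Z\delta$. Every positive one has strictly positive $(3,\ell)$-coordinate. In a decomposition of $\gamma$ into such roots, some summand lies in $\gamma+N\mathbb Z\delta$, and that summand already has $(3,\ell)$-coordinate at least $m$. So the decomposition is trivial, and (Q6) supplies $M$. ∎

**Lemma 13.** *Let $\eta\in\mathcal T$ and $w\in W$. If $S_{v,t}\cong S_{v,\eta\cdot wt}$ whenever both are defined, then $\eta=1$.*

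*Proof.* Fix a root $\beta$. For each $m$ with $2\le m\le N-2$, the map $t\mapsto\eta\cdot wt$ carries a hypersurface $t^\alpha=q^{-m}$ onto the hypersurface $t^\beta=\eta^\beta q^{-m}$. By Lemma 12, the latter is either contained in the non-regular locus or equal to one of the hypersurfaces $t^\beta=q^{\pm m}$. Thus
$$\eta^\beta\in\{1,\ q^{2m},\ q^{m-1},\ q^m,\ q^{m+1}\}.$$
If $\eta^\beta\ne1$, this holds for at most four values of $m$. There are at least eight values, so $\eta^\beta=1$ for every root $\beta$. ∎

### 7.2. Proof of Theorem 1

Take the variety of Proposition 11, and let $Z$ be a dense open subset on which both projections to $\mathcal P$ are étale. All differentials below are relative to the $v$-line. Define $M:Z\to GL(L\otimes\mathbb C)$ by
$$d\log t^\lambda=d\log t'^{\,M\lambda},$$
where both sides are extended linearly in the exponent.

**Step 1: $M$ permutes the root lines.** Fix a root $\alpha$. Let $v$ have prime order $N\ge11$, and let $2\le m\le N-2$. Let $V$ be a component of the divisor $t^\alpha=q^{-m}$ in the fibre $Z_v$.

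At a very general point of $V$, Lemma 12 gives $A_{v,t'}\cong S_{v,t}$ a simple module of dimension $m<N$. By Theorem 2, $X_{t'^N}$ is singular. By Lemma 10 and irreducibility, there is a root $\beta$ with $t'^{\,N\beta}=1$ on all of $V$. Comparing conormal lines gives $M\alpha\in\mathbb C\beta$ along $V$.

The pairs $(v,q^{-m})$ considered are Zariski dense in $\mathbb G_m^2$, and the map $(v,t^\alpha):Z\to\mathbb G_m^2$ is open. So the union of these subvarieties $V$ is dense in $Z$. Hence $M\alpha$ lies on a root line at every point of $Z$.

**Step 2: $M$ is a constant rational multiple of an isometry.** At any point, write $M\alpha=c_\alpha\beta_\alpha$ with $\beta_\alpha$ a root. If $\alpha,\alpha',\alpha+\alpha'$ are roots, their images span three distinct coplanar root lines. These form a system of type $A_2$, so $c_\alpha=\pm c_{\alpha'}$. Since the root system is irreducible, all $c_\alpha$ agree up to sign.

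So $M=cg$, where $c$ is a scalar and $g$ is an isometry of $L$. As $Z$ is irreducible, we can take $g$ constant. Change the identification $L\cong D^\perp$ by $g$. Then
$$d\log t^\lambda=c\,d\log t'^{\,\lambda}\qquad(\lambda\in L).$$

Differentiating gives $dc\wedge d\log t'^{\,\lambda}=0$ for all $\lambda$. So $c$ is constant on each component of each $Z_v$. Comparing residues on a normal compactification of that component shows that $c\in\mathbb Q$. A regular function on $Z$ with only rational values is constant. Replacing $g$ by $-g$ if necessary, we have $c=b/a$ with $a,b$ coprime positive integers.

**Step 3: the correspondence is the diagonal.** Fix $v$ of prime order $N>\max(b,10)$ with $Z_v\neq\emptyset$. On a component of $Z_v$, the function $t^at'^{-b}$ is constant. So the component is dense in a coset $\{(s^b,\tau s^a):s\in\mathcal T\}$, for some $\tau\in\mathcal T$. Since $\mathcal Z$ is closed,
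$$S_{v,s^b}\cong A_{v,\tau s^a}\qquad\text{whenever the left side is defined.} \tag{6}$$

Fix a root $\alpha$ and any $x$ with $x^b=q^{-2}$. For very general $s$ with $s^\alpha=x$, the left side of (6) has a simple module of dimension $2$. As in Step 1, $(\tau s^a)^{N\beta}=1$ for a root $\beta$. By genericity of $s$, we must have $\beta=\pm\alpha$. So $(\tau^\alpha x^a)^N=1$ for all $b$ choices of $x$. Hence $b$ divides $aN$, which forces $b=1$.

If $\eta\in\mathcal T$ satisfies $\eta^a=1$, then (6) gives $S_{v,s}\cong S_{v,\eta s}$. Lemma 13 gives $\eta=1$. Therefore $a=1$.

For $w\in W$, equation (6) and Lemma 10 now give
$$S_{v,s}\cong A_{v,\tau s}\cong A_{v,\,w\tau\cdot ws}\cong S_{v,\,\tau^{-1}w\tau\cdot ws}.$$
By Lemma 13, $\tau$ is $W$-fixed. So $\tau=1$.

Thus $t=t'$ on $Z_v$ for infinitely many $v$ with $Z_v\ne\emptyset$, and hence on all of $Z$. Since $\mathcal Z$ is closed, it contains the whole diagonal over $\mathcal P^\circ$. This is the required isomorphism.

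**Step 4: the last assertion.** Suppose $q$ is not a root of unity, and let $t\in\mathcal T$. The homomorphism $t^{-1}(q^{\mathbb Z})\to\mathbb Z$ given by the exponent of $q$ extends to a real linear form on $L\otimes\mathbb R$. So the roots with $t^\alpha=q^{-1}$ lie in an open half-space. After applying an element of $W$, we may assume they are all positive.

Now $u_{3\ell}/u_{3j}=q\,t^{\alpha_j}$, where $\alpha_j=\varepsilon_{3\ell}-\varepsilon_{3j}-\delta$ is a negative root of $L$. So $e$ is defined at this parameter. Lemma 10(1) finishes the proof. ∎

For $d=1,2$, every isometry of $L$ lies in $W$, so any identification $L\cong D^\perp$ works in Theorem 1. For $d=3$, any identification works after possibly multiplying it by $-1$.

## 8. Proof of Theorem 3

By [B1, §5.4],
$$J_{\min}\subset J_{\min}^\hbar\subset\sqrt{(t^{[D]})},$$
and the first two ideals vanish for positive pairs. So assume that $(D_i\cdot D_j)$ is negative semidefinite.

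We show that a classical product $\vartheta_p^2$ has infinitely many terms $t^\beta\vartheta_r$ with $\beta\in\sum\mathbb N[D_j]$. This suffices. Indeed, products are finite sums modulo any monomial prime containing $J_{\min}$. Each such prime must then contain some $t^{[D_j]}$. Since $J_{\min}$ is a radical monomial ideal, $t^{[D]}\in J_{\min}$.

By Perron–Frobenius, there are real $a_j>0$ with $(\sum a_jD_j)\cdot D_i\le0$ for all $i$. Moreover, every nonzero null vector of the intersection matrix has full support. The piecewise linear function $f$ with values $a_j$ on the ray generators is positive and locally concave on $B\setminus0$.

No part of the universal cover of $B\setminus0$ can develop onto a closed half-plane minus the origin, since concavity would give $f(x)+f(-x)\le0$ on its boundary. So the universal cover develops isomorphically onto an open convex cone.

Fix $0\ne p\in B(\mathbb Z)$, with successive lifts $p_0,p_1,\dots$ in this cone. For $Q$ near $r=p_0+p_k$, the half-lines $Q+\mathbb R_{\ge0}p_0$ and $Q+\mathbb R_{\ge0}p_k$ are straight broken lines. Together they cross every lifted ray strictly between $p_0$ and $p_k$. They contribute to $\vartheta_p^2$ a term $t^{\beta_k}\vartheta_r$ with
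$$\beta_k\in(k-1)[D]+\sum_j\mathbb N[D_j].$$
The $\beta_k$ take infinitely many values.

It remains to exclude cancellation. Pairs of straight lines have coefficient $1$. Suppose a pair with a bend had class $\beta_k$. The sum $\beta'$ of the wall classes it uses would then lie in the span of the $[D_j]$. By (Q1), $\beta'\in NE(Y)$ and $\beta'\cdot D_j\ge0$ for all $j$, with at least one strict inequality.

Write $\beta'=E_+-E_-$, where $E_\pm$ are effective boundary divisors with no common component. Then $E_+\neq0$, and
$$0\le\beta'\cdot E_+\le E_+^2\le0 .$$
So $\beta'\cdot E_+=0$, and $E_+$ is a null vector. But then $E_+$ has full support, which gives $\beta'\cdot E_+>0$. This contradiction completes the proof. ∎

## References

* [B1] P. Bousseau, *Quantum mirrors of log Calabi–Yau surfaces and higher genus curve counting*, Compos. Math. 156 (2020); arXiv:1808.07336.
* [B2] P. Bousseau, *The quantum tropical vertex*, Geom. Topol. 24 (2020).
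* [B3] P. Bousseau, *Strong positivity for the skein algebras of the 4-punctured sphere and of the 1-punctured torus*, Comm. Math. Phys. 398 (2023).
* [BC] P. Bousseau, S. Chattopadhyay, *Intrinsic mirror symmetry for orbifold cubic surfaces and the $A_1$ spherical DAHA*, arXiv:2609.38556.
* [BG] K. A. Brown, I. Gordon, *Poisson orders, symplectic reflection algebras and representation theory*, J. Reine Angew. Math. 559 (2003).
* [CBS] W. Crawley-Boevey, P. Shaw, *Multiplicative preprojective algebras, middle convolution and the Deligne–Simpson problem*, Adv. Math. 201 (2006).
* [CMR] L. Chekhov, M. Mazzocco, V. Rubtsov, *Quantised Painlevé monodromy manifolds, Sklyanin and Calabi–Yau algebras*, Adv. Math. 376 (2021).
* [DM] B. Davison, T. Mandel, *Strong positivity for quantum theta bases of quantum cluster algebras*, Invent. Math. 226 (2021).
* [EG] P. Etingof, V. Ginzburg, *Noncommutative del Pezzo surfaces and Calabi–Yau algebras*, J. Eur. Math. Soc. 12 (2010).
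* [EOR] P. Etingof, A. Oblomkov, E. Rains, *Generalized double affine Hecke algebras of rank 1 and quantized del Pezzo surfaces*, Adv. Math. 212 (2007); numbering as in arXiv:math/0406480.
* [GHK1] M. Gross, P. Hacking, S. Keel, *Mirror symmetry for log Calabi–Yau surfaces I*, Publ. Math. IHÉS 122 (2015).
* [GHK2] M. Gross, P. Hacking, S. Keel, *Moduli of surfaces with an anti-canonical cycle*, Compos. Math. 151 (2015).
* [K] N. Katz, *Rigid local systems*, Ann. of Math. Studies 139 (1996).
* [KSU] P. Kennedy-Hunt, Q. Shafi, A. Urundolil Kumaran, *Refined curve counting with descendants and quantum mirrors*, arXiv:2502.17236.
* [LZ] J. Lai, Y. Zhou, *Mirror symmetry for log Calabi–Yau surfaces II*, published online 2025; arXiv:2201.12703.
* [M] T. Mandel, *Scattering diagrams, theta functions, and refined tropical curve counts*, J. London Math. Soc. 104 (2021).
* [MNTY] G. Muller, B. Nguyen, K. Trampel, M. Yakimov, *Poisson geometry and Azumaya loci of cluster algebras*, arXiv:2209.11622.
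* [R] E. Rains, *Filtered deformations of elliptic algebras*, preprint (2021).
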